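\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand\defin[1]{\textbf{\emph{#1}}}
\newcommand\FF{\mathbf F}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\Out{\mathrm{Out}}
\newcommand\Ext{\mathrm{Ext}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\FS{\mathrm{FS}}
\newcommand\rk{\operatorname{rk}}
\newcommand\val{\operatorname{val}}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cV{\mathcal V}
\newcommand\cX{\mathcal X}
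\newcommand\bD{\mathbf D}
\newcommand\bG{\mathbf G}
\newcommand\bK{\mathbf K}
\newcommand\bL{\mathbf L}
\newcommand\bR{\mathbf R}
\newcommand\bU{\mathbf U}
\newcommand\eps{\varepsilon}

\begin{document}

\title{On the spectral gap and the $\ell^p$-cohomology of $\Out(\FF_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $1<p<\infty$, we show that the unreduced $\ell^p$-cohomology of $\Out(\FF_n)$ and of $\Aut(\FF_n)$ is non-zero in exactly one degree, the virtual cohomological dimension, and that it is Hausdorff there. We draw three consequences from the case $p=2$: the Laplacians are invertible in all other degrees, the cohomology with coefficients in any tempered unitary representation is concentrated in the top degree, and the top $\ell^2$-Betti number, shown to be positive by Gaboriau and No\^us, is the absolute value of the Euler characteristic.
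\end{abstract}

\begin{center}
\textbf{R\'esum\'e}\medskip

\begin{minipage}{0.85\linewidth}\small
Pour tout $1<p<\infty$, la cohomologie $\ell^p$ non r\'eduite de $\Out(\FF_n)$ et de $\Aut(\FF_n)$ est non nulle en un seul degr\'e, la dimension cohomologique virtuelle, et elle y est s\'epar\'ee. En particulier, les laplaciens de ces groupes sont inversibles dans tous les autres degr\'es.
\end{minipage}
\end{center}

\noindent\textbf{keywords:} $\ell^p$-cohomology, spectral gap, Novikov--Shubin invariants, $\ell^2$-Betti numbers, $\Out(\FF_n)$, $\Aut(\FF_n)$.

\noindent\textbf{MSC:} 20F28, 20J06, 20F65, 22D10.

\section{Presentation of the results}

The $\ell^2$-Betti numbers of a group measure the kernels of its combinatorial Laplacians. They ignore the rest of the spectrum near $0$, which is recorded by the Novikov--Shubin invariants and by the unreduced $\ell^2$-cohomology \cite[Chapter 2]{Luc}. The difference is already visible on $\FF_2\times\Z$: all its $\ell^2$-Betti numbers vanish, yet $0$ lies in the spectrum in degrees $1$ and $2$. In this paper cohomology is always unreduced. It is \defin{Hausdorff} when the coboundaries form a closed subspace.

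\subsection{$\Aut(\FF_n)$ and $\Out(\FF_n)$}

The groups $\Out(\FF_n)$ and $\Aut(\FF_n)$ act properly and cocompactly on contractible complexes, the spines, of dimensions $2n-3$ and $2n-2$ \cite{CV,Hat}. Gaboriau and No\^us proved that the $\ell^2$-Betti numbers in these degrees are positive, and asked whether the other ones vanish for $\Out(\FF_n)$ \cite[Theorem 1.1, Question 1.2]{GN}. They record the vanishing in degree $1$ for $n\ge3$, and a result of Ab\'ert and Gaboriau in degree $2$ for $n\ge 5$. For the outer automorphism group of a free Coxeter group, Gaboriau, Guerch and Horbez obtained the vanishing in about half of the degrees \cite{GGH}, by the method of \cite{ABFG}. That method uses infinite abelian stabilizers as negligible pieces. Such groups have no spectral gap, so they are not negligible for the following statement.

\begin{theorem}\label{th:main}
Let $n\ge2$, and let $(\Gamma,d)$ be $(\Out(\FF_n),2n-3)$ or $(\Aut(\FF_n),2n-2)$. For every $1<p<\infty$,
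\[H^k(\Gamma;\ell^p\Gamma)=0\quad\text{for all }k\ne d,\]
and $H^d(\Gamma;\ell^p\Gamma)$ is Hausdorff and non-zero.
\end{theorem}

Let $\Delta_k$ be the Laplacian on the $\ell^2$-cochains of the spine. A unitary representation is \defin{tempered} if it is weakly contained in the regular one.

\begin{corollary}\label{cor:main}
Let $(\Gamma,d)$ be as above.
\begin{enumerate}
\item The operator $\Delta_k$ is invertible for $k\ne d$, and $0$ is an isolated eigenvalue of $\Delta_d$. Thus all the Novikov--Shubin invariants of $\Gamma$ are $\infty^+$, and the projection onto $\ker\Delta_d$ is a higher Kazhdan projection over $C^*_r(\Gamma)$ in the sense of \cite{LNP}.
\item If $V$ is tempered, then $H^k(\Gamma;V)=0$ for $k\neq d$. If moreover $n\ge3$ and $V\ne0$, then $H^d(\Gamma;V)\ne0$.
\item $\beta^{(2)}_k(\Gamma)=0$ for $k\ne d$, and $\beta_d^{(2)}(\Gamma)=|\chi(\Gamma)|$.
\end{enumerate}
\end{corollary}

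The last item answers the question of \cite{GN}; the asymptotics of $\chi(\Out(\FF_n))$ are given in \cite{BV}. The theorem of Gaboriau and No\^us is used only for the non-vanishing statements. For comparison, vanishing below the rank with $L^p$-coefficients for lattices in higher rank simple groups is proved in \cite{BBBS}. Our argument says nothing about the endpoint $p=1$.

\begin{question}
Does $H^k(\Out(\FF_n);\ell^1)$ vanish for all $k<2n-3$?
\end{question}

\subsection{A vanishing result with Banach coefficients}

Our induction requires more groups and more coefficients. For a non-abelian free group $F$ and $H\le\Out(F)$, let $H^{[m]}$ be the group of $m$-tuples of automorphisms of $F$ which all represent the same element of $H$, and put $H^{[0]}=H$. It is an extension of $H$ by $F^m$, and $\Out(F)^{[1]}=\Aut(F)$.

Let $G$ be a countable group and $1<p<\infty$. A \defin{$p$-module} is a complex UMD Banach space $V$ with an isometric $G$-action and a unital Boolean homomorphism $S\mapsto 1_S$, from the subsets of $G$ to commuting projections of $V$, such that
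\[g1_Sg^{-1}=1_{gS},\qquad \|v\|^p=\|1_Sv\|^p+\|v-1_Sv\|^p.\]
A module is \defin{admissible} if it is a $p$-module for some $p$. The model is $\ell^pG$.

\begin{theorem}\label{th:banach}
Let $n\ge2$, $m\ge0$, $\Gamma=\Out(\FF_n)^{[m]}$ and $d=2n-3+m$. For every admissible $V$, the groups $H_k(\Gamma;V)$ and $H^k(\Gamma;V)$ vanish for $k\ne d$, and $H^d(\Gamma;V)$ is Hausdorff.
\end{theorem}

The proof filters by free factor systems. Non-abelian factors are handled by non-amenability (Section~\ref{s:stab}). Cyclic factors produce abelian groups of Dehn twists. Their homology does not vanish, but it depends only on the part of $V$ where the twists are close to the identity, and these parts are independent for twists which do not commute. This reduces their contribution to a combinatorial statement about each abelian subgroup (Sections~\ref{s:glue} and~\ref{s:cyclic}). One degree is still missing at that point, and it is gained in Section~\ref{s:proof}.

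Several ideas are borrowed. Working relative to a free factor in the sphere complex goes back to Hatcher and Vogtmann \cite{HV}, and the hypertrees come from McCullough and Miller \cite{MM}. Cut vertices are used as in \cite{CGV,BMP,Bru}. Lemma~\ref{l:straight} is modelled on the decomposition theorem of \cite{DDJO}. The use of ultrapowers to obtain closed ranges is standard; see \cite{BS}.

\section{Admissible coefficients}

Chain complexes are over $\C$ and bounded below, and $C[k]$ is $C$ shifted up by $k$. For a complex $C$ of $G$-modules, put
\[\nu(G,C)=\inf\{k: H_k(G;C\otimes V)\ne0\text{ for some admissible }V\},\qquad \nu(G)=\nu(G,\C).\]
This is invariant under quasi-isomorphism. For a direct sum or a finite filtration, it is at least the minimum over the pieces. We say that $C$ is of \defin{finite type} if it is quasi-isomorphic to a complex of finitely generated free modules. This holds if $C$ has finitely many orbits of cells, with stabilizers of type $FP_\infty$.

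Admissibility passes to duals, to ultrapowers, to $\ell^p$-sums of copies of a $p$-module, and to closed subspaces invariant under $G$ and all the $1_S$. It also passes to a subgroup $H$: use the projections $1_{SR}$, where $R$ represents $H\backslash G$.

If $g_1,\dots,g_L$ freely generate a free group, then on a $p$-module
\begin{equation}\label{e:free}
\|g_1+\dots+g_L\|\le L^{1/p}+L^{1-1/p}.
\end{equation}
Indeed, restrict to this free group, and let $S_i^\pm$ be the set of reduced words beginning with $g_i^{\pm1}$. Then $g_iv=1_{S_i^+}g_iv+g_i1_{S_i^-}v$, and the two resulting sums are bounded by the two terms of \eqref{e:free}. In particular $\nu(F)\ge1$ for a non-abelian free group $F$.

\begin{lemma}\label{l:nu}
\begin{enumerate}
\item $\nu(G,\mathrm{Ind}_H^GC)\ge\nu(H,C)$. If $H$ is normal or of finite index, $\nu(G,C)\ge\nu(H,C)$.
\item $\nu(G_1\times G_2,C_1\otimes C_2)\ge\nu(G_1,C_1)+\nu(G_2,C_2)$.
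\item Let $C$ be of finite type. Then $\nu(G,C)\ge k$ if and only if $\Ext^j_G(C,V)=0$ for all $j<k$ and all admissible $V$. In that case $\Ext^k_G(C,V)$ is Hausdorff.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from Shapiro's lemma, the Hochschild--Serre spectral sequence and the transfer.

(2) Let $P\to C_1$ be a free resolution. The complex $P\otimes_{G_1}V$ is exact below $\nu_1=\nu(G_1,C_1)$, so we can truncate it, keeping the cycles in degree $\nu_1$. Each remaining term is a directed union of admissible $G_2$-modules, for the projections $1_{G_1\times S}$. Now take the homology of $G_2$.

(3) By reflexivity and the closed range theorem, $\nu\ge k$ is equivalent to the vanishing of $\Ext^{<k}$ together with the Hausdorff property of $\Ext^k$. Assume that $\Ext^{k-1}(C,V)=0$ and that $\Ext^k(C,V)$ is not Hausdorff. There is then a bounded sequence of $(k-1)$-cochains at distance $1$ from the coboundaries, whose coboundaries tend to $0$. It defines a non-zero class of degree $k-1$ in an ultrapower of $V$.
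\end{proof}

An invertible isometry $t$ of a UMD space has a bounded functional calculus for functions of bounded variation on the circle, with a bound depending only on the space, and this calculus commutes with every operator commuting with $t$ \cite{BGM}. Let $P_{t,\eps}$ be the idempotent attached to the arc $\{e^{i\theta}:|\theta|\le\eps\}$. These idempotents are uniformly bounded, $\|(t-1)P_{t,\eps}\|=O(\eps)$, and $t-1$ is invertible on $\ker P_{t,\eps}$.

\begin{lemma}\label{l:straight}
Let $V$ be admissible. Let $t_1,\dots,t_k\in G$ be such that any two of them commute or freely generate a free group. For all small enough $\eps_1,\dots,\eps_k$ there are commuting idempotents $J_i$, bounded independently of the $\eps_i$, such that $\ker J_i=\ker P_{t_i,\eps_i}$, and $J_iJ_j=0$ whenever $t_i$ and $t_j$ do not commute.
\end{lemma}

\begin{proof}
Write $P_i=P_{t_i,\eps_i}$ and $\eps=\max\eps_i$. If $t_i,t_j$ do not commute, the elements $t_i^kt_j^k$ ($k\geq 1$) are free, and
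\[P_iP_j=P_i\Big(\frac1L\sum_{k=1}^Lt_i^kt_j^k\Big)P_j+O(L\eps).\]
By \eqref{e:free}, all such products have norm at most some $\eta$ which tends to $0$ with $\eps$.

Let $\tau$ range over the sets of indices of commuting families, including $\emptyset$. Put $P_\tau=\prod_{i\in\tau}P_i$ and $Q_\tau=P_\tau\prod_{i\notin\tau}(1-P_i)$. Up to $O(\eta)$, the $Q_\tau$ are orthogonal idempotents with sum $1$, and $P_i=\sum_{\tau\ni i}Q_\tau$. Choose distinct integers $c_\tau$. The Riesz projections of $\sum c_\tau Q_\tau$ are exactly orthogonal idempotents $e_\tau=Q_\tau+O(\eta)$. The operator $W=\sum e_\tau P_\tau=1+O(\eta)$ is invertible. Put
\[J_i=W^{-1}\Big(\sum_{\tau\ni i}e_\tau\Big)W=W^{-1}\sum_{\tau\ni i}e_\tau P_\tau .\]
Then $J_i$ vanishes on $\ker P_i$ and $\|J_i-P_i\|<1$, so the kernels agree. The other properties are clear.
\end{proof}

\section{Free splittings and the boundary of Outer space}

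From now on $F$ is free of rank $n\ge2$, and $d=2n-3+m$. A \defin{system} is the set of conjugacy classes of the non-trivial factors $A_i$ in a decomposition $F=A_1*\dots*A_k*F'$. Its \defin{corank} is $\rk F'$. We allow $\emptyset$ and $\{F\}$, and call the systems other than $\{F\}$ proper. Systems are ordered by inclusion up to conjugacy. The letter $B$ always denotes a system of $c\ge0$ cyclic factors, and $G_B\le\Out(F)$ is the subgroup fixing each member of $B$.

A \defin{splitting} $\sigma$ is a marked finite graph of groups with trivial edge groups, whose vertices with trivial group have valence at least $3$. Let $T_\sigma$ be its Bass--Serre tree and $\cV(\sigma)$ its system of vertex groups $F_v$. The non-trivial splittings with $\cV(\sigma)\ge\cA$ are the simplices of a complex $\FS(\cA)$, the dimension being the number of edges minus one. It is contractible for every proper $\cA$, by \cite{Hat} and \cite[Theorem C]{BG}.

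For a poset $\cX$, let $\Sigma\cX$ be its augmented chain complex, a chain of $k$ elements having degree $k$. If $\cX$ is an upward closed set of proper systems $\ge B$, let $\FS^{\cX}$ be the subcomplex where $\cV(\sigma)\in\cX$. The fibres of $\cV$ over the sets $\cX_{\ge\cA}$ are contractible. So Quillen's fibre lemma gives, equivariantly,
\begin{equation}\label{e:quillen}
C_*(\FS^{\cX})\simeq C_*(\cX),\qquad C_*(\FS(B),\FS^{\cX})\simeq\Sigma\cX .
\end{equation}

The group $\Out(F)^{[m]}$ acts on splittings $\sigma$ equipped with $m$ \defin{basepoints}, that is, cells of $T_\sigma$; the $i$-th automorphism moves the $i$-th basepoint. There is an embedding
\begin{equation}\label{e:plus}
\Out(F)^{[m]}\hookrightarrow\Out(F*\langle s_1\rangle*\dots*\langle s_m\rangle).
\end{equation}
It sends $(\varphi_i)$ to the automorphism which is $\varphi_1$ on $F$ and maps $s_i$ to $w_is_iw_i^{-1}$, where $\varphi_1=\mathrm{ad}(w_i)\varphi_i$. On splittings, it corresponds to joining the $i$-th basepoint to a new vertex with group $\langle s_i\rangle$. The stabilizer of a splitting with basepoints has a subgroup of finite index
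\begin{equation}\label{e:stab}
\prod_v F_v^{\,s_v-1}\rtimes\Aut(F_v),\qquad s_v=\val(v)+\#\{\text{basepoints over }v\}
\end{equation}
(see \cite{BJ,Lev}). For non-abelian $F_v$, the factor is $\Out(F_v)^{[s_v]}$.

The ways of blowing up a vertex of valence $s$ are the splittings of its group with $s$ labelled \defin{legs}. These are half-infinite edges, which count in the valences and are part of the marking. Equivalently, they are the sphere systems in a doubled handlebody with $s$ boundary spheres \cite{Hat}.

\begin{lemma}\label{l:legs}
Let $F'$ be free of rank $g\geq0$, let $\cA$ be a system of $F'$, and let $s\ge1$, with $s\ge3$ if $g=0$. Consider the complex spanned by the splittings of $F'$ with $s$ legs and $\cV\ge\cA$, including the trivial one, graded by the number of edges. Its homology is concentrated in degree $s-3$ if $g=0$, is concentrated in degree $s-1$ if $g\geq 1$ and $\cA=\{F'\}$, and vanishes otherwise.
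\end{lemma}

\begin{proof}
The cases $(g,s)=(0,3),(1,1)$ are immediate. For $g\ge2$ and $s=0$, the complex is acyclic unless $\cA=\{F'\}$, in which case it is $\C$ in degree $0$. In the other cases, forget the last leg and filter by the number of remaining edges. The fibre is the chain complex of the Bass--Serre tree, relative to the ends of the lifted legs. Its homology is $\C$ in degree $0$ if $s=1$. If $s\ge2$, it is $\tilde H_0(F'\times\{1,\dots,s-1\})$ in degree $1$. In both cases it forms a constant coefficient system.
\end{proof}

\paragraph{Frames.} Let $\cN\sqcup\cP$ be a proper system with $\cN\ne\emptyset$. A vertex of $\sigma\in\FS(\cN\sqcup\cP)$ is \defin{marked} if its group contains a conjugate of a member of $\cN$. The \defin{frame} of $\sigma$ is obtained by collapsing the edges which touch no marked vertex, and then subdividing the edges with both ends marked. Attach to $\sigma$ the pair
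\[\Big(\sum_{w\text{ unmarked}}(2\rk F_w-2+\val w),\ \#\{\text{edges touching a marked vertex}\}\Big).\]
A collapse either preserves the frame and this pair, or lowers the pair lexicographically. We get a finite filtration of $C_*(\FS(\cN\sqcup\cP))$. Its graded pieces are sums, over frames, of tensor products of complexes as in Lemma~\ref{l:legs}. So a frame contributes homology only if each of its unmarked vertex groups is trivial or belongs to $\cP$. If it has $e$ edges and $u$ unmarked vertices, $c_0$ of which have non-trivial group, then it contributes only in dimension
\begin{equation}\label{e:frame}
e+\sum_w(\val w-3)+2c_0-1=2e-3u+2c_0-1 .
\end{equation}

Let $\bG(B)$ be the quotient of $C_*(\FS(B))$ spanned by the splittings with $\cV(\sigma)=B$. For $B=\emptyset$, the next statement is the homological form of the connectivity expected for the simplicial boundary of Outer space in \cite{Bru}. Analogues are proved in \cite{PW,BMP}.

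\begin{proposition}\label{p:conn}
If $c\le1$, then $\bG(B)$ has no homology in dimensions below $2n-2-c$.
\end{proposition}

\begin{proof}
We use induction on $n$. A pointed splitting has a base vertex $v$, with trivial group and arbitrary valence. We grade pointed splittings by their number of edges, and a collapse which makes $F_v$ non-trivial counts as $0$. Let $\bL(F,B)$ be spanned by the pointed splittings with $\cV=B$; here $F$ may have rank one. Let $\bL^{\rm cut}$ be the subcomplex where removing $v$ disconnects the graph, and let $\bL^1=\bL/\bL^{\rm cut}$.

The complex $\bL(F,\emptyset)$ is acyclic, because collapsing the edge at $v$ is a bijection from the cells with $\val v=1$ to the others. Filter $\bL^{\rm cut}(F,B)$ by the number of components. The graded pieces are sums of tensor products of at least two complexes $\bL^1(F_i,B_i)$ of smaller rank, and one of the $B_i$ is empty. By induction on the rank, $\bL^1(F,\emptyset)$ and $\bL^{\rm cut}(F,B)$ are acyclic.

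Let $\bL'\subset\bL(F,B)$ be the subcomplex where $\val v\ge2$. Forgetting $v$ maps its cells to those of $\bG(B)$. The fibre is the chain complex of $T_\sigma$ relative to its vertices with non-trivial group. The homology of this fibre is a non-zero constant coefficient system in degree $c$. It therefore suffices to show that $\bL''=\bL'/\bL^{\rm cut}$ has no homology below degree $2n-1$.

Define $\bD(\cA)$ like $\bL''$, with the condition $\cV\ge\cA$ in place of $\cV=B$, and filter it by $h=\val v\ge2$. In the graded pieces, $v$ is joined by $h$ edges to a single vertex of rank $n-h+1$, which is then blown up. By Lemma~\ref{l:legs}, $\bD(\emptyset)$ has homology only in degree $2n-1$. For a proper free factor $N$, the complex $\bD(\{N\})$ has homology only in degree $2(n-\rk N)+1$. All the other $\bD(\cA)$ are acyclic. In particular $\bD(B)$ has homology only in degree $2n-1$.

The total complex $\bigoplus_{B=\cA_0<\dots<\cA_k}\bD(\cA_k)[k]$ is quasi-isomorphic to $\bL''$, since the interval $(B,\cV(\sigma)]$ is a cone unless $\cV(\sigma)=B$. Filter it by $\cA_k$. The pieces which are not acyclic are $\bD(B)$ and the complexes
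\[\Sigma(B,\{N\})\otimes\bD(\{N\})[1],\]
where $N$ is proper and $(B,\{N\})$ is the open interval. By \eqref{e:quillen} and induction, $\Sigma(B,\{N\})$ has no homology below degree $2\rk N-2-c$; this is trivially true if $\rk N=1$. So these pieces have no homology below degree $2n-c\geq 2n-1$.
\end{proof}

\section{Stabilizers of systems with a non-abelian factor}\label{s:stab}

\begin{proposition}\label{p:stab}
Let $\cN\sqcup\cP$ be a system of corank $r$, where $\cN=\{N_1,\dots,N_l\}$ consists of $l\ge1$ non-abelian factors and $\cP$ of $c$ cyclic ones. Let $H_i\le\Out(N_i)$, and let $C_i$ be complexes of $H_i$-modules such that $\nu(H_i^{[s]},C_i)\ge\nu_i+s$ for all $s\ge0$. Let $H\le\Out(F)$ consist of the elements which fix each member of the system and induce an element of $H_i$ on each $N_i$. Then
\[\nu\Big(H^{[m]},\bigotimes_iC_i\Big)\ge\sum_i\nu_i+2r+2l+c-2+m .\]
\end{proposition}

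\begin{proof}
We use induction on $r+l+c$. If this number is $1$, the statement is the hypothesis. Otherwise, tensor with the chain complex of the contractible complex $\FS(\cN\sqcup\cP)$, and filter by frames. Consider a frame $\sigma$ which contributes, with $e,u,c_0$ as in \eqref{e:frame}. Let $l'$ be its number of marked vertices and $b=e-u-l'+1$ its first Betti number. Since the splitting is non-trivial, $b+l'+c_0\ge2$.

Tensor further with $C_*(T_\sigma)^{\otimes m}\simeq\C$, and filter each factor by the subcomplex of marked vertices. The quotient is a sum over the stars of the unmarked vertices, and each star has homology only in degree $1$ relative to its ends. So each graded piece assigns $m'$ basepoints to marked vertices and the others to unmarked ones, and it raises the degree by $m-m'$.

By \eqref{e:stab}, the stabilizer of such a piece virtually has a direct factor $\prod H_v^{[s_v]}$, where $v$ runs over the marked vertices and $H_v\le\Out(F_v)$ is defined like $H$. This factor acts trivially on the homology coming from the unmarked vertices. Let $r_v,l_v,c_v$ be the numbers attached to the system induced on $F_v$. We have
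\[\sum r_v=r-b,\qquad\sum l_v=l,\qquad\sum c_v=c-c_0,\qquad\sum s_v=e+m',\]
and $r_v+l_v+c_v<r+l+c$ for each $v$. By induction and Lemma~\ref{l:nu}, the value of $\nu$ on the piece is at least
\[(2e-3u+2c_0-1)+(m-m')+\sum_i\nu_i+2(r-b)+2l+(c-c_0)-2l'+e+m'.\]
This exceeds the required bound by $b+l'+c_0-2\ge0$.
\end{proof}

\section{Twists lying in an abelian subgroup}\label{s:glue}

Let $B\ne\emptyset$. Let $\cE(B)$ be the set of proper systems $\ge B$ in which some member of $B$ lies in a non-abelian factor. Let $\bK_0\subset C_*(\FS(B),\FS^{\cE(B)})$ be spanned by the splittings with $\cV(\sigma)=B$ whose graph becomes a forest when the vertices with non-trivial group are removed. We call these vertices \defin{black}. By the frame filtration with $\cN=B$ and $\cP=\emptyset$, this inclusion is a quasi-isomorphism. Hence
\[\bK=\bigoplus_{\sigma\in\bK_0}\sigma\otimes C_*(T_\sigma)^{\otimes m}\ \simeq\ \Sigma\cE(B)\]
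as complexes of $G_B^{[m]}$-modules. The cells of $\bK$ are splittings with $m$ basepoints, and we still denote them by $\sigma$. Their frames satisfy $e-u=n-1$, so the top dimension is $2n-4+m=d-1$. It is attained only when $u=1$ and all the basepoints lie on edges.

Each half-edge and each basepoint at a black vertex defines a \defin{twist} by the generator of the vertex group. The twists at one vertex have product $1$. By \eqref{e:stab}, the twists generate a free abelian normal subgroup $D_\sigma$ of finite index in the stabilizer of $\sigma$. This group can only grow when passing to a face. In particular $\bK$ is of finite type.

\begin{proposition}\label{p:abelian}
Let $A\le G_B^{[m]}$ be abelian and let $M\ge1$. Call $\sigma$ \defin{saturated} if $t^M\in A$ for all $t\in D_\sigma$. The quotient $\bK^A$ of $\bK$ spanned by the saturated cells has no homology below dimension $d-1$.
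\end{proposition}

We shall split $\bK^A$ into complexes of the following kind.

\subsection{Gluing trees}

A \defin{configuration} $\cC$ consists of finite sets of \emph{parts} (at least one), \emph{sites} and \emph{markers}. A part is a set of at least two \emph{legs}. A leg is either attached to a site or \emph{inert}. A marker is attached to a part or to a site. The graph formed by the parts, the sites and the attached legs is required to be connected. The legs and markers attached to a site carry weights in an abelian group, with sum $0$ at each site.

A \defin{gluing} partitions the legs and markers attached to each site into \emph{bundles} of total weight $0$. It equips each bundle with a \emph{shift}, that is, a $\Z$-valued function modulo constants. A bundle without legs must be a single marker. The incidence graph between the parts and the bundles with legs must be a forest. Its components are the \emph{clusters}. The \emph{ends} of a cluster are its bundles and its inert legs.

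A \defin{cell} consists of a gluing and of the following data for each cluster: a tree without bivalent vertices whose leaves are the ends of the cluster, and, for each marker of the cluster, an edge or an inner vertex of this tree. Its degree is the number of edges plus the number of markers lying on edges.

A face is obtained by collapsing an edge which carries no marker, or by sliding a marker to an endpoint of its edge. Collapsing the edge at an end $\beta$ cuts the tree into branches. This face, like the one where a marker slides to $\beta$, counts only when $\beta$ is a bundle and the result is a cell for a gluing obtained by splitting $\beta$. The markers which land on $\beta$ must become one-element bundles. Otherwise the face is $0$. We obtain a chain complex $\bK(\cC)$.

\begin{lemma}\label{l:config}
$\bK(\cC)$ has no homology below degree $h(\cC)=2\sum_E(|E|-1)-1+\#\{\text{markers}\}$, where $E$ runs over the parts.
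\end{lemma}

\begin{proof}
We use induction on $h(\cC)$, and then on the number of attached legs. The case $h=1$ is trivial. Two legs of different parts, attached to the same site, can be \emph{fused} with a given relative shift: they become one leg, their weights are added and their parts are merged. This preserves $h$. The new complex is the quotient of $\bK(\cC)$ spanned by the cells in which the two legs lie in one bundle with that shift.

\emph{Case 1: there is a marker $\mu$.} Filter by the degree of the cell obtained by forgetting $\mu$. The chain complex of the tree of a cluster, relative to its leaves, has homology only in degree $1$. That homology is the space of functions with sum zero on the ends. Since the parts are glued along a forest, this space is $\bigoplus_EZ(E)$, where $E$ runs over the parts of the cluster and $Z(E)$ is the space of functions with sum zero on $E$. When the tree is cut into branches, $Z(E)$ goes identically to the branch containing $E$.

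The part $E$ is joined to $\mu$ by a unique path in the forest. Record this path as a \emph{route} $\rho$. It consists of the successive pairs of legs sharing a bundle, with their relative shifts. If $\mu$ is attached to a site, it also includes the first leg $y$, in the bundle of $\mu$, with its shift relative to $\mu$. Let $E_\rho$ be the last part of the route. Let $\cC_\rho$ be obtained by fusing the pairs of $\rho$, deleting $\mu$ and, if applicable, adding its weight to that of $y$. The summand $Z(E_\rho)$ survives in a face exactly when the route does. So the first page of the spectral sequence is
\[\bigoplus_\rho Z(E_\rho)\otimes\bK(\cC_\rho)[1],\qquad h(\cC_\rho)=h(\cC)-1 .\]

One correction is needed if $\mu$ is attached to a site and has weight $0$. The fibre then has one more cell, of degree $0$, where $\mu$ is a bundle by itself. The boundary map to this cell is evaluation at $y$ on the routes with no pair, and is zero on the other routes. It is onto, and $\cC_\rho$ is the same for all routes with no pair. So the first page is again a sum of copies of the complexes $\bK(\cC_\rho)[1]$. We conclude by induction.

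\emph{Case 2: there is no marker, and some leg $j\in E$ is inert.} If $|E|\ge3$, replace $j$ by a marker attached to $E\smallsetminus\{j\}$. If $E=\{i,j\}$, then $i$ is attached to a site carrying another leg, because $h>1$. Replace $E$ by a marker at this site, with the weight of $i$. Delete the edge at $j$ and put the marker where this edge was attached. This identifies $\bK(\cC)$ with the new complex shifted by $1$, and $h$ drops by $1$.

\emph{Case 3: there is no marker and no inert leg.} If a site has a single leg, delete the site and make the leg inert; the complex does not change. Otherwise the graph of parts and sites has no vertex of valence one, so it contains a cycle. Let $j,x$ be the two legs of this cycle at one of its sites.

The cells in which $j$ and $x$ lie in different bundles form a subcomplex. The quotient is a sum of complexes in which $j$ and $x$ are fused. Filter the subcomplex by the size of the bundle of $j$. In each summand of the graded complex, this bundle is fused into one inert leg. The resulting configuration is still connected, because the rest of the cycle joins the part of $j$ to the site through $x$. All these configurations have the same $h$ and fewer attached legs.
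\end{proof}

\subsection{Proof of Proposition~\ref{p:abelian}}

Let $Y$ be the set of conjugates of the members of $B$. For every cell $\sigma$, it is the set of black vertices of $T_\sigma$. Each component of $T_\sigma\smallsetminus Y$ is a finite tree, and we call its set of endpoints a \emph{hyperedge}. The \defin{pattern} of $\sigma$ is the resulting $F$-invariant hypertree on $Y$, together with the hyperedge or the point of $Y$ where each basepoint lies. The group $D_\sigma$ depends only on the pattern. One \emph{refines} a pattern by replacing hyperedges, equivariantly, by hypertrees on the same vertices. A basepoint lying in such a hyperedge goes to one of the new hyperedges or vertices. The pattern of a face refines that of the cell.

Let $R$ be the normal closure of $B$ in $F$. Then $T_\sigma/R$ is a tree with set of black vertices $\bar Y=Y/R$, and the hyperedges embed in it. Let $x,y\in\bar Y$ be distinct, and let $z$ be a third point of $\bar Y$ or a basepoint. We say that \emph{$x$ separates $y$ from $z$} if $z$ is not in the component of $y$ in $(T_\sigma/R)\smallsetminus\{x\}$.

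\medskip\noindent\emph{Step 1. It cannot happen that $x$ separates $y$ from $z$ in one saturated pattern, while $y$ separates $x$ from $z$ in another.}

By \eqref{e:plus} we may assume that $z\in\bar Y$. The group $R$ is a free product of cyclic groups indexed by $\bar Y$. Each twist has a representative in $\Aut(F)$ acting trivially on $\bar Y$. It is unique up to conjugation by $R$, because $F/R$ acts freely on $\bar Y$. Killing the factors other than $x,y,z$ thus maps the group generated by all twists to the group of basis-conjugating outer automorphisms of $\FF_3$. The latter is free on three partial conjugations $\beta_x,\beta_y,\beta_z$, as follows from McCool's presentation \cite{McC}.

In the first pattern, the twist at $x$ in the direction of $z$ maps to a conjugate of $\beta_x^{\pm1}$. In the second, the twist at $y$ in the direction of $z$ maps to a conjugate of $\beta_y^{\pm1}$. Their $M$-th powers do not commute, although both lie in $A$. This is a contradiction.

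\medskip\noindent\emph{Step 2. Decomposition.}
We may assume that there is a saturated pattern. Write $y\sim_xz$ if there is no saturated pattern in which $x$ separates $y$ from $z$. On $\bar Y\smallsetminus\{x\}$ this is an equivalence relation, and each basepoint is related to exactly one class or to none. By Step 1, we always have $y\sim_xz$ or $x\sim_yz$.

Call a pattern \emph{tame} if $x$ never separates $y$ from $z$ when $y\sim_xz$. Saturated patterns are tame. Let $E\ni x$ be a hyperedge of a tame pattern, viewed in $\bar Y$. Suppose that a vertex or basepoint $z$ is reached from $E$ through a vertex $z'\in E\smallsetminus\{x\}$, with $z\neq z'$. Then $z'$ separates $x$ from $z$, so $x\not\sim_{z'}z$, and therefore
\begin{equation}\label{e:proj}
z'\sim_xz .
\end{equation}
Split $E$ and its translates at $x$ according to the classes of $\sim_x$, moving to $x$ the basepoints of $E$ which are related to none of these classes. By \eqref{e:proj}, the new pattern is still tame.

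Now let $\Pi$ be a tame pattern with no proper tame refinement. All these splittings are trivial for $\Pi$. By \eqref{e:proj} again, $x$ separates $y$ from $z$ in $\Pi$ if and only if $y\not\sim_xz$. Hence all such $\Pi$ have the same image modulo $R$. Since hyperedges embed modulo $R$, every tame pattern has exactly one such refinement $\Pi$. Consequently $\bK^A$ is the direct sum, over $\Pi$, of the complexes spanned by the saturated cells whose pattern is refined by $\Pi$.

\medskip\noindent\emph{Step 3. Identification of the summands.}
Associate to $\Pi$ the following configuration $\cC$. The parts are the $F$-orbits of hyperedges and the sites are the members of $B$. The legs are the orbits of pairs formed by a hyperedge and one of its vertices. The markers are the basepoints. The weight of a leg or marker at a site is the class of the $M$-th power of its twist in $D_\Pi/(A\cap D_\Pi)$.

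The hyperedges at a point of $Y$ form a free $\Z$-set, whose orbits are the legs at the corresponding site. To pass to a pattern refined by $\Pi$ is to group them, $\Z$-invariantly, into finite classes, and to add each basepoint sitting there to at most one class. This amounts to choosing bundles and shifts. The merged hyperedges are finite exactly when the forest condition holds. The new twists are the products of the old ones over the bundles. So the new pattern is saturated exactly when all the bundles have weight $0$.

The summand is therefore $\bK(\cC)[-1]$. As $\sum(|E|-1)=n-1$, we have $h(\cC)=d$, and Lemma~\ref{l:config} applies.\qed

\section{The contribution of the cyclic factors}\label{s:cyclic}

Bering proved that for each rank there is an integer $M$ with the following property \cite[Main Theorem]{Ber}: if $s,t$ are linearly growing outer automorphisms of the free group of that rank, then $\langle s^M,t^M\rangle$ is abelian or free of rank two. Under \eqref{e:plus}, the non-trivial elements of the groups $D_\sigma$ grow linearly. We fix the integer $M$ for the rank $n+m$, and we write $D'_\sigma=\{t^M:t\in D_\sigma\}$. Lemma~\ref{l:straight} then applies to every finite family in $\bigcup_\sigma D_\sigma'$.

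\begin{proposition}\label{p:cyclic}
Let $B\ne\emptyset$ and $G=G_B^{[m]}$. Then $\nu(G,\Sigma\cE(B))\ge d-1$. Moreover, let $V$ be admissible, and assume that no non-zero vector is fixed by $D_\sigma'$ for a cell $\sigma$ of dimension $d-1$. Then $\Ext^{d-1}_G(\Sigma\cE(B),V)=0$.
\end{proposition}

\begin{proof}
Let $U$ be admissible, and put $U_t=\bigcup_{\eps>0}\ker P_{t,\eps}$. For commuting $t_1,\dots,t_k$,
\begin{equation}\label{e:span}
t\in\langle t_1,\dots,t_k\rangle\quad\Longrightarrow\quad U_t\subset U_{t_1}+\dots+U_{t_k}.
\end{equation}
Indeed $t-1$ is invertible on $\ker P_{t,\eps}$ and has norm $O(\eps')$ on the range of $\prod P_{t_i,\eps'}$. So $(1-P_{t,\eps})\prod P_{t_i,\eps'}=0$ for small $\eps'$.

Let $\Theta_\sigma$ be the finite set of the $M$-th powers of the twists of $\sigma$, and put $U_\sigma=\sum_{t\in\Theta_\sigma}U_t$. By \eqref{e:span}, $\bK'=\bigoplus_\sigma\sigma\otimes U_\sigma$ is a $G$-subcomplex of $\bK\otimes U$. The space $U_\sigma$ is an increasing union of finite direct sums of $D'_\sigma$-modules, on each of which some $t-1$ is invertible. So $H_*(D'_\sigma;U_\sigma)=0$, and $H_*(G;\bK')=0$. Therefore
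\[H_*(G;\bK\otimes U)=H_*(G;\mathbf Q),\qquad \mathbf Q=\bigoplus_\sigma\sigma\otimes U/U_\sigma .\]

\emph{The complex $\mathbf Q$ is exact in dimensions $k<d-1$.} Let $X_0$ be a finite subcomplex of $\bK$, and let $X_0^A$ denote its quotient spanned by the saturated cells. By Proposition~\ref{p:abelian}, for each abelian subgroup $A$ there is a finite subcomplex $X\supset X_0$ such that $H_k(X_0^A)\to H_k(X^A)$ is zero. This property depends only on the intersection of $A$ with a finite set. The abelian subgroups form a compact subset of $\{0,1\}^G$, so one $X$ works for all $A$.

Let $\Theta=\bigcup_{\sigma\in X}\Theta_\sigma$. By Lemma~\ref{l:straight}, for small $\eps$ the spaces $\ker P_{t,\eps}$, $t\in\Theta$, generate a distributive lattice. Sums and finite intersections commute with increasing unions, so the same is true of the $U_t$. Hence there is an algebraic decomposition \cite[Chapter 1, Proposition 7.1]{PP}
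\[U=\bigoplus_{\omega\subset\Theta}U(\omega),\qquad U_t=\bigoplus_{\omega\not\ni t}U(\omega).\]
If $s,t$ do not commute, then $U_s+U_t=U$ by Lemma~\ref{l:straight}. So when $U(\omega)\ne0$, the group $\langle\omega\rangle$ is abelian, and $\omega=\Theta\cap\langle\omega\rangle$ by \eqref{e:span}. The part of $\mathbf Q$ supported on $X$ is thus $\bigoplus_\omega X^{\langle\omega\rangle}\otimes U(\omega)$. Every $k$-cycle supported on $X_0$ bounds there. This proves the first assertion.

\emph{The dimension $d-1$.} Take $U=V^*$, a $q$-module say. By hypothesis, $\sum_{t\in\Theta_\sigma}(t-1)U$ is dense in $U$ for each top-dimensional $\sigma$. Hence $P_{\sigma,\eps}=\prod_{t\in\Theta_\sigma}P_{t,\eps}$ tends strongly to $0$ with $\eps$.

Every class in $H_{d-1}(G;\bK\otimes U)$ is represented by a chain $z\in\bK_{d-1}\otimes U$ with $\partial z\in\bK'$. Fix the support of $z$ and a small $\eps_0$. Then $z$ belongs to the Banach space $Z$ of the chains with this support whose boundary has coefficient in $\sum_{t\in\Theta_\rho}\ker P_{t,\eps_0}$ at each face $\rho$. The map $Z\to H_{d-1}(G;\bK\otimes U)$ is continuous for the quotient seminorm. Indeed, a $q$-summable sequence in $Z$ defines a class with coefficients in $\ell^q(\mathbb N;U)$, so its image tends to $0$.

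Apply Lemma~\ref{l:straight} to the finitely many $t$ involved, each taken twice, with parameters $\eps_0$ and $\eps<\eps_0$. Let $J_\sigma=\prod_{t\in\Theta_\sigma}J_{t,\eps}$. It has the same kernel as $P_{\sigma,\eps}$, so $J_\sigma=J_\sigma P_{\sigma,\eps}$ tends strongly to $0$. Let $I_\eps=\prod_\sigma(1-J_\sigma)$, the product being over the support of $z$. This operator preserves each $\ker P_{t,\eps_0}$. So $I_\eps z\in Z$, and $I_\eps z\to z$. On the other hand $I_\eps z\in\bK'$, so that $I_\eps z$ represents $0$.

Thus the boundaries are dense in the cycles, and every $(d-1)$-cocycle with values in $V$ vanishes on the cycles. Since $\Ext^{d-1}$ is Hausdorff by Lemma~\ref{l:nu}(3), it is zero.
\end{proof}

\section{Proof of Theorem~\ref{th:banach} on admissible coefficients}\label{s:proof}

Let $\cQ(B)$ be the set of proper systems $\ge B$ having a non-abelian factor. Put
\[\bR(B)=C_*(\FS(B),\FS^{\cQ(B)})\simeq\Sigma\cQ(B).\]
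This complex is spanned by the splittings whose vertex groups are trivial or cyclic and include the members of $B$. It is of finite type over $G_B^{[m]}$, and so is $\bG(B)$. We prove by induction on $n$, for all $m$ and all $B$, that
\begin{equation}\label{e:goal}
\nu(G_B^{[m]},\bR(B))\ge d-c .
\end{equation}

\medskip\noindent\emph{Step 1. If $\cX=\cQ(B)$, or if $B\neq\emptyset$ and $\cX=\cE(B)$, then $\nu(G_B^{[m]},C_*(\cX))\ge d-c$.}

In $\cQ(B)$, discard from each system the cyclic factors which are not in $B$. In $\cE(B)$, discard the factors which contain no member of $B$. This retracts $\cX$ equivariantly, by a monotone map, onto a subposet $\cX'$. Filter the chains of $\cX'$ by their largest element $\cA$. The pieces are induced from the complexes $\Sigma\cX'_{<\cA}$.

Let $N_1,\dots,N_l$ be the non-abelian factors of $\cA$, of ranks $n_i<n$. Let $B_i$ be the set of the $c_i$ members of $B$ lying in $N_i$, and let $\cX_i$ be the analogue of $\cX$ for $(N_i,B_i)$. The closed interval $[B,\cA]$ is a product of $l$ bounded posets, with proper parts $\cX_i'$. Hence \cite{Wal}
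\[\Sigma\cX'_{<\cA}\simeq\Big(\bigotimes_i\Sigma\cX_i\Big)[l-1].\]
Proposition~\ref{p:stab} applies with $H_i=G_{B_i}$ and $\nu_i=2n_i-3-c_i$. This follows from the induction hypothesis for $\cQ$, and from Proposition~\ref{p:cyclic} for $\cE$. The system $\cA$ has $c'=c-\sum c_i$ cyclic factors and corank $r=n-c'-\sum n_i$. We obtain the bound
\[(l-1)+\sum_i(2n_i-3-c_i)+2r+2l+c'-2+m=d-c .\]

\medskip\noindent\emph{Step 2. The case $B\ne\emptyset$.}
Write $G=G_B^{[m]}$. Step 1 and Proposition~\ref{p:cyclic} give $\nu(G)\ge d-c$, through the triangle $C_*(\cE(B))\to\C\to\Sigma\cE(B)$. The same triangle for $\cQ(B)$ then gives \eqref{e:goal}.

We need slightly more. The kernel of the surjection $C_*(\FS(B),\FS^{\cE(B)})\to\bR(B)$ is $C_*(\FS^{\cQ(B)},\FS^{\cE(B)})$. It is of finite type, since the other two complexes are, and it has $\nu\ge d-c$ by Step 1. So $\Ext_G^{d-c}(\bR(B),V)$ injects into $\Ext_G^{d-c}(\Sigma\cE(B),V)$. By Proposition~\ref{p:cyclic},
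\begin{equation}\label{e:extra}
\Ext^k_G(\bR(B),V)=0\quad\text{for all }k\le d-c
\end{equation}
whenever $c\ge2$, or $c=1$ and $V$ has no non-zero vector fixed by a group $D'_\sigma$ with $\sigma$ top-dimensional.

\medskip\noindent\emph{Step 3. Separating the fixed vectors.}
Let $\Gamma=\Out(F)^{[m]}$, and let $V$ be a $p$-module over $\Gamma$. Fix a norm on $H_1(F;\mathbb R)$, and put $|u|_\gamma=|\gamma^{-1}u|$ for $\gamma\in\Gamma$. Let $a$ be a conjugacy class of cyclic free factors, with homology class $\pm\bar a$. For $u\in H_1(F;\Z)\smallsetminus\Z\bar a$ and $k\ge1$, put
\[S(a,u,k)=\{\gamma\in\Gamma:|u|_\gamma>k|\bar a|_\gamma\}.\]
The finite products of the projections $1_{S(a,u,k)}$ form a decreasing net. By the norm identity, it converges strongly to a projection $\pi_a$. These projections commute with one another and with all the $1_S$, and $\gamma\pi_a\gamma^{-1}=\pi_{\gamma a}$. If $\{a,b\}$ is a system, then $S(a,\bar b,1)\cap S(b,\bar a,1)=\emptyset$, so $\pi_a\pi_b=0$.

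Let $\sigma$ be a top-dimensional cell of the complex $\bK$ for $B=\{a\}$, and let $v$ be fixed by $D'_\sigma$. We claim that $\pi_av=v$. A class $u\notin\Z\bar a$ is non-zero in the homology of the graph, so it crosses some half-edge at the black vertex a non-zero number of times, algebraically. Thus some $t\in D'_\sigma$ satisfies $t\bar a=\bar a$ and $tu=u+j\bar a$ with $|j|>2k$. Let $S$ be the complement of $S(a,u,k)$. The sets $t^iS$ are pairwise disjoint, and $\|1_{t^iS}v\|=\|1_Sv\|$ for all $i$. So $1_Sv=0$, and the claim follows.

Consequently, for every $B\neq\emptyset$, the vanishing \eqref{e:extra} holds for the admissible $G_B^{[m]}$-module
\[V/V_B\cong\Big(1-\sum_{a\in B}\pi_a\Big)V,\qquad\text{where } V_B=\bigoplus_{a\in B}\pi_aV .\]

\medskip\noindent\emph{Step 4. The case $B=\emptyset$.}
The inclusions $\bR(B)\subset\bR(B\smallsetminus\{a\})$, with the simplicial signs, define total complexes
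\[\mathbf T=\bigoplus_{B}\bR(B)[c],\qquad\bU=\bigoplus_{B\ne\emptyset}\bR(B)[c-1],\qquad\bU_a=\bigoplus_{B\ni a}\bR(B)[c-1].\]
Here $\bU_a$ is a quotient of $\bU$, and there is a triangle $\bU\to\bR(\emptyset)\to\mathbf T$. A given splitting $\sigma$ occurs once for each subset $B$ of $\cV(\sigma)$. These occurrences form the augmented chain complex of a simplex. Hence $\mathbf T\simeq\bG(\emptyset)$ and $\bU_a\simeq\bG(\{a\})$.

The normal subgroup $F^m$ acts trivially on these complexes, and $\nu(F^m)\ge m$. Proposition~\ref{p:conn} therefore gives
\[\nu(\Gamma,\mathbf T)\ge d+1,\qquad\nu(G_{\{a\}}^{[m]},\bU_a)\ge d .\]
Now consider the exact sequence of complexes of $\Gamma$-modules
\[0\to\prod_a\Hom(\bU_a,\pi_aV)\to\Hom(\bU,V)\to\prod_{B\ne\emptyset}\Hom\big(\bR(B)[c-1],V/V_B\big)\to0 .\]
By Shapiro's lemma, the $\Gamma$-cohomology of the left term vanishes below degree $d$. Filter the right term by $c$. By Step 3, its $\Gamma$-cohomology vanishes up to degree $(d-c)+(c-1)=d-1$. So $\Ext^k_\Gamma(\bU,V)=0$ for $k<d$. The triangle gives the same for $\bR(\emptyset)$, and Lemma~\ref{l:nu}(3) yields \eqref{e:goal} for $B=\emptyset$. The induction is complete.

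\medskip
Finally, Step 1 and \eqref{e:goal} give $\nu(\Gamma)\ge d$, through the triangle $C_*(\cQ(\emptyset))\to\C\to\bR(\emptyset)$. The group $\Gamma$ is of type $FP_\infty$ and has rational cohomological dimension at most $d$. Lemma~\ref{l:nu}(3) completes the proof.\qed

\section{Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:main}}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Theorem~\ref{th:banach} with $m=0,1$, only the non-vanishing remains. The dual of $H^d(\Gamma;\ell^p\Gamma)$ is the kernel of $\partial_d$ on the $\ell^q$-chains of the spine, where $1/p+1/q=1$. Let $I$ be the set of $q\in(1,\infty)$ for which this kernel is zero. By \cite[Theorem 1.1]{GN}, $2\notin I$. It suffices to show that $I$ is open and closed.

For $q\in I$, the map $\partial_d$ is an isomorphism onto the $(d-1)$-cycles, so it is bounded below. Being bounded below is an open condition on a complex interpolation scale \cite{Sne}. So $I$ is open.

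Let $q_i\in I$ converge to $q\in(1,\infty)$, and let $M_i$ be the norm of $\partial_d^{-1}$ on the $\ell^{q_i}$-cycles. Choose cycles $y_i$ of norm $1$ with $\|\partial_d^{-1}y_i\|\ge M_i/2$. An ultraproduct of the spaces $\ell^{q_i}\Gamma$ is a $q$-module, so its homology in degree $d-1$ vanishes. Hence $y_i=\partial_dw_i+o(1)$ along the ultrafilter, with $w_i$ bounded. It follows that $M_i/2\le O(1)+o(M_i)$, so the $M_i$ are bounded along the ultrafilter. Passing to the limit on finitely supported chains, we see that $\partial_d$ is bounded below on $\ell^q$. So $I$ is closed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For $p=2$, all the coboundary maps have closed range, and the cohomology is non-zero exactly in degree $d$. This gives (1), and (3) follows from the Euler--Poincar\'e formula.

The inverses of the $\Delta_k$ for $k\ne d$, and the projection onto $\ker\Delta_d$, are matrices over $C^*_r(\Gamma)$. They act on the cochains with values in any tempered $V$. So $H^k(\Gamma;V)=0$ for $k\neq d$, and $H^d(\Gamma;V)$ is the range of this non-zero projection. For $n\ge3$ the algebra $C^*_r(\Gamma)$ is simple \cite{BH}, so it acts faithfully on every non-zero $V$. This proves (2).
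\end{proof}

\end{document}
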